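\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
{\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\def\Z{\mathbb Z}\def\cN{\mathcal N}\def\cM{\mathcal M}\def\cA{\mathcal A}
\def\cT{\mathcal T}\def\cE{\mathcal E}\def\cC{\mathcal C}\def\cF{\mathcal F}
\def\ep{\epsilon}\def\Bh{\widehat B}\def\vh{\hat v}\def\Bs{B^\sharp}
\def\one{\mathbf 1}\def\ls{\lambda_*}

\begin{document}
\title{The Critical Density of the Facilitated Exclusion Process in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{flushleft}
{\bf Keywords:} Facilitated exclusion process, conserved lattice gas, absorbing-state transition, critical density.
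\par\medskip
{\bf AMS subject classifications:} 60K35, 82C22, 82C26
\end{flushleft}

\begin{abstract}
The Facilitated Exclusion Process on $\Z^d$, started from a product measure of density $\rho$, is expected to freeze below a critical density and to remain active above it. We locate this transition in high dimensions. Let $\ls=1.1760\ldots$ be the positive solution of $\lambda^2=2(1-e^{-\lambda})$. We prove that for each $\ep>0$ and all large $d$ the system freezes whenever $2d\rho\le\ls-\ep$, and keeps a positive density of active particles forever whenever $2d\rho\ge\ls+\ep$. The process is neither monotone nor abelian. The analysis rests on a counting lemma, which forces Poisson statistics over arbitrarily long times, and on a study of the last jumps made before freezing.
\end{abstract}

\section{Introduction}\label{intro}

The Facilitated Exclusion Process (FEP), or Conserved Lattice Gas, is a Markov process $\eta_t$ on $\{0,1\}^{\Z^d}$. A particle is {\it active} if some neighboring site is occupied, and {\it isolated} otherwise. Each active particle makes {\it attempts} at rate one: it picks one of the $2d$ neighboring sites uniformly and moves there if that site is empty. Isolated particles do nothing. The initial state is the Bernoulli measure of density $\rho<1$.

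Simulations of this model and its variants \cite{RPV,L,HL,GLS4,ERSS} indicate a critical density $\rho_c$ which separates a frozen phase from an active one. For $d=1$ one has $\rho_c=1/2$, and Goldstein, Lebowitz, and Speer \cite{GLS} determined how the frozen state approaches hyperuniformity as $\rho\nearrow1/2$. Their Fluctuation Conjecture for $d\ge2$ begins with the existence of $\rho_c$. They note the geometric bound $\rho_c\le1/2$, and remark that they have no positive lower bound. Here we prove that for large $d$ both phases occur, and that the transition takes place at density $(0.588\ldots+o(1))/d$.

The closest rigorous work concerns other models. Kim, Lee, and Seo \cite{KLS} prove absorption at some densities below $2^{-d}$ when the facilitating particle must lie directly behind the jumping one. For activated random walk and the stochastic sandpile a transition is known to exist (see \cite{ST,FG,CFT}), and Junge, Kaufman, and Meisel \cite{JKM} found the high-dimensional limit of the critical density of the former. The results on these last two models use the abelian property and monotonicity, neither of which the FEP has. L\"ubeck and Hucht \cite{LH} give a nonrigorous mean-field treatment of a variant of the FEP with long jumps.

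We state the result in Section~\ref{results} and prove the counting lemma in Section~\ref{poisson}. Sections~\ref{frozen} and~\ref{active} treat the frozen and the active phase.

\section{Statement of the result}\label{results}

\begin{definition}
The FEP {\it freezes} if almost surely only finitely many attempts are made from each site. It {\it stays active} if the density of active particles is bounded away from zero uniformly in time. Let $\rho_c^-(d)$ be the supremum of those $\rho$ such that it freezes at every smaller density, and $\rho_c^+(d)$ the infimum of those $\rho$ such that it stays active at every larger density.
\end{definition}

\begin{theorem}\label{main}
Let $\ls$ be the positive solution of $\lambda^2=2(1-e^{-\lambda})$.

\smallskip\noindent
(a) If $\lambda<\ls$, there are $C$ and $d_0$ such that for $d\ge d_0$ and $\rho\le\lambda/(2d)$ the expected total number of attempts from the origin is at most $C/d$.

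\smallskip\noindent
(b) If $\lambda>\ls$, there is a $d_0$ such that for $d\ge d_0$ and $\rho\ge\lambda/(2d)$ the density of active particles is at least $(2d)^{-3}$ at all times.
\end{theorem}

\begin{corollary}
$\lim_{d\to\infty}2d\rho_c^-(d)=\lim_{d\to\infty}2d\rho_c^+(d)=\ls$.
\end{corollary}

In case (a), $\eta_t$ converges almost surely to a configuration of isolated particles, so the limiting state $\nu_\rho$ of \cite{GLS} exists. In case (b), every limit point of the time-averaged law is a translation invariant stationary state with a positive density of active particles.

\begin{remark}\label{heur}
Here is the origin of $\ls$. Suppose that a particle lands next to $k$ isolated ones. It jumps again unless its clock is the last of the $k+1$ to ring, and each neighbor jumps with probability $1/2$. Set
\[
f(k)=\frac k{k+1},\qquad p(m)=Ef(\mathrm{Poisson}(m))=1-\frac{1-e^{-m}}m .
\]
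If $k$ is Poisson with mean $\lambda=2d\rho$, one jump causes on average $p(\lambda)+\lambda/2$ others, and this equals 1 at $\lambda=\ls$. The difficulty is that time tends to infinity {\it before} $d$ does. The system therefore has unlimited time in which to build correlations and inhomogeneities.
\end{remark}

\noindent{\bf Notation:} Let $D=2d$. We write $P$ for the operator which averages over nearest neighbors, $h_s=e^{s(P-I)}$, and $Q=DP^2-I$. Thus $Q(x,y)\in\{1/D,2/D\}$ at graph distance two, and $Q(x,y)=0$ otherwise. The number of occupied neighbors of $x$ is $n_t(x)$, and $a_t(x)$ indicates an active particle at $x$. Since adjacent particles are both active, the generator satisfies the gradient identity (cf.\ \cite{ERSS})
\be\label{grad}
\mathcal L\eta=(P-I)a .
\ee
Attempt $j$ is made at time $t_j$ from the site $w_j$. It is {\it blocked} if its target is occupied. We use the following terms.

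\begin{itemize}
\item A {\it sojourn} is the stay of a particle at a site, from time 0 or from one of its attempts until its next attempt.
\item A {\it probe} at $z$ is a pair $(j,z)$ with $z\sim w_j$, whether or not $z$ is the target. The number of particles adjacent to $z$ just before $t_j$, not counting the one at $w_j$, is $k(j,z)$.
\item A {\it contact} of $y$ is an attempt, not from $y$, whose target is adjacent to $y$. Contacts occur at rate $Qa(y)$. Blocked contacts occur at the same rate as blocked attempts from neighbors of $y$ to sites other than $y$.
\end{itemize}

We work up to a time $T$ on an even torus with $N$ sites and $\lfloor\rho N\rfloor$ uniformly placed particles, and set $\cN=N/D$. The torus is always taken large in terms of $d$ and $T$, so that local expectations approximate those on $\Z^d$. Constants $C,c>0$ never depend on $d$, $T$, or $N$, and $o(\cdot)$ refers to $d\to\infty$.

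Finally, consider at most $r$ events, each with a site and a time, and fix a distance $r_0$. Give each event a height one greater than the largest height of an earlier event within distance $r_0$. The sites and heights form the {\it record} of the events (the normal form of \cite{CF}). It determines the order of any two events within distance $r_0$. Attaching each event to a nearby one of height one less produces a forest, so there are at most $(eN/r)^r(4(D+1)^{r_0})^{r+1}$ records for $r\le N$, with $2^N$ replacing the first factor otherwise. For $r\ge ND^{-3}$ this is at most $D^{Cr}$, whatever the value of $T$.

\section{Poisson statistics of sparse sets}\label{poisson}

Let $\Omega$ be a finite set, and let $\Omega_\alpha$, $\alpha\in\cA$, be finitely many subsets of size at most $\Delta$. Call $\alpha$ and $\beta$ {\it twins} if $\alpha=\beta$ or $|\Omega_\alpha\cap\Omega_\beta|>\Delta D^{-1/5}$. For $X\subset\cA$ let $n_\omega=\#\{\alpha\in X:\omega\in\Omega_\alpha\}$. Let $\cT$ be a family of {\it tests} $\tau:\Omega\to[-1,1]$. Let $\Psi$ be a finite set of functions on $\{0,1,\ldots\}$, each the sum of a linear function and a function with a finite limit at infinity, and write $\bar\psi(m)=E\psi(\mathrm{Poisson}(m))$.

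\begin{definition}
$X$ is {\it $\ep$-Poisson} if there is a probability measure $q\le D^{1/100}/|\cA|$ on $\cA$ such that, with $m_\omega=|X|\,q\{\alpha:\omega\in\Omega_\alpha\}$,
\be\label{poi}
\Bigl|\sum_\omega\tau(\omega)\bigl(\psi(n_\omega)-\bar\psi(m_\omega)\bigr)\Bigr|\le\ep\bigl(|X|\Delta+|\Omega|\bigr)\quad\text{for all }\tau\in\cT,\ \psi\in\Psi .
\ee
\end{definition}

\begin{lemma}\label{count}
Given $\ep$, $R$, and $\Psi$, there is a $c>0$ such that the following holds for large $D$. Suppose that each $\alpha$ has at most $R$ twins, $D\le k\le|\cA|/\sqrt D$, and $|\cT|\le e^{k/\log D}$. Then at most
\[
(|\cA|/k)^k\exp\bigl(-ck(\log D)^{1/3}\bigr)
\]
sets $X$ of size $k$, containing no two distinct twins, fail to be $\ep$-Poisson.
\end{lemma}

The proof combines the Stein--Chen equation \cite{Ch}, multiplicative updates as in \cite{TTV}, and the fingerprints of the container method \cite{BMS,SaT}. Related approximations by mixtures of product measures appear in \cite{CD,KS}.

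\begin{proof}
By the Stone--Weierstrass theorem it suffices to treat $\psi(n)=n$ and finitely many functions $\psi(n)=u^n$, $0<u<1$, with error $\ep k\Delta$ in \eqref{poi}. For these
\be\label{stein}
\psi(n)-\bar\psi(m)=n\varphi(m,n-1)-m\varphi(m,n),
\ee
where $\varphi=1$ or $\varphi(m,n)=-\int_u^1x^ne^{-(x-u)m}dx$, respectively.

Let $\theta=(\log D)^{-1/3}$ and $J=\lceil\theta^{-2}\rceil$. We first find a function $F$ such that, uniformly in all arguments,
\be\label{est}
\begin{gathered}
EF(m,\mathrm{Bin}(n,\theta))=\varphi(m,n)+o(1),\\
|F(m,i+1)-F(m,i)|\le3^J(1-1/J)^i .
\end{gathered}
\ee
It is enough to do this with $x^n$ in place of $\varphi$, for $u\le x\le1-\theta$. Put $\zeta=1-\theta/J$ and $A=\lceil\log x/\log\zeta\rceil$. Then $J/2\le A\le CJ/\theta$, and $x^n=y^A+O(1/A)$ with $y=\zeta^n$. As in \cite{NR}, $y^A$ is the mean of the Chebyshev polynomial $T_{|W|}(y)$, where $W$ is a sum of $A$ random signs. Discarding $|W|>J$ costs $2e^{-J^2/2A}=o(1)$. It leaves a polynomial of degree at most $J$ whose coefficients have absolute sum at most $3^J$. Finally, for $1\le j\le J$ we have $y^j=Ez_j^{\mathrm{Bin}(n,\theta)}$, where $z_j=1-(1-\zeta^j)/\theta\in[0,1-1/J]$. This proves \eqref{est}.

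Let $X$ be a failing set. Starting from the uniform measure we update $q$ a total of $I=\lfloor\ep/32\theta\rfloor$ times. Each update changes $\log q$ by at most $\ep$, so $q\le D^{1/100}/|\cA|$ throughout, and the twins of elements of $X$ have $q$-measure $o(1)$. At each stage some $\tau,\psi$ violate the required bound. By \eqref{stein}, for one choice of sign the function
\[
V(\alpha)=\pm\frac1\Delta\sum_{\omega\in\Omega_\alpha}\tau(\omega)\,\varphi\bigl(m_\omega,n_\omega-\one_X(\alpha)\bigr)
\]
has an average over $X$ which exceeds its $q$-mean by at least $\ep-o(1)$.

Sample $X$ independently at rate $\theta$. Define $\widehat V(\alpha)$ by replacing $\varphi$ with $F$, evaluated at the number of sampled $\beta\ne\alpha$ with $\omega\in\Omega_\beta$. If $\alpha$ has no twin in $X\setminus\{\alpha\}$, then \eqref{est} and the Efron--Stein and Cauchy--Schwarz inequalities give
\[
\mathop{\rm Var}\widehat V(\alpha)\le9^JD^{-1/5}\sup_nn(1-\theta/J)^{n-1}=o(1).
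\]
Truncate $\widehat V$ to $[-1,1]$. For some sample of size at most $2\theta k$, its average over $X$ still exceeds its $q$-mean by $\ep-o(1)$. Replace $q$ by the normalization of $qe^{\ep\widehat V/2}$. By Hoeffding's lemma this raises $\sum_X\log q$ by at least $k\ep^2/4$.

The union $Y$ of the samples has size at most $\ep k/16$. Hence the final $q$ satisfies $\sum_{X\setminus Y}\log(|\cA|q)\ge kI\ep^2/8$. Given $Y$, there are at most $e^{Ck\log(1/\theta)}$ choices of samples, tests, and signs, and these determine $q$. Given $q$ and $r=|X\setminus Y|$, there are at most $e^{-kI\ep^2/8}|\cA|^r/r!$ choices of $X\setminus Y$. There are at most $|\cA|^{k-r}/(k-r)!$ choices of $Y$. Summing over $r$ proves the lemma.
\end{proof}

\section{Proof of Theorem~\ref{main}(a)}\label{frozen}

Fix $\lambda<\ls$ and let $\rho\le\lambda/D$. Let $M$ be the number of attempts in $[0,T]$, and $\cM=EM+\cN$. It suffices to prove $EM\le C\cN$, since we may then let $N\to\infty$ and $T\to\infty$. We fix a small $\ep>0$; constants which multiply $\ep$ do not depend on it. There are five steps:

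\begin{enumerate}[{\bf Step 1:}]
\item Bound the mean density seen by active particles.
\item Set aside the sojourns which last too long.
\item Bound $EM$ in terms of the counts $k(j,z)$.
\item Express these counts in the form required by Lemma~\ref{count}.
\item Apply the lemma.
\end{enumerate}

\step1 Let $K$ be either $P$, or a probability kernel with the lattice symmetries and a nonnegative Fourier transform. Let $\xi$ be $\eta$ minus its spatial mean. By \eqref{grad}, the energy $\ip\xi{K(I-P)^{-1}\xi}$ has drift at most $-2\ip a{K\xi}+2K(0)\sum_xa(x)$. The energy is nonnegative, or at least $-\rho^2N$ if $K=P$. Its initial mean is at most $C\rho N(K(0)+1/D)$, because $\sum_{l\ge1}P^{2l}(0)=O(1/D)$ on $\Z^d$ \cite{Mo}. Therefore
\be\label{coul}
E\int_0^T\ip a{K\eta}\,dt\le(\rho+K(0))EM+C\rho N\bigl(K(0)+1/D\bigr).
\ee
This is at most $C\cM/D$ when $K(0)\le1/D$. In particular there are on average $o(\cM)$ blocked attempts. Taking $K=P^2$ gives
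\be\label{meank}
\frac1DE\sum_{(j,z)}k(j,z)=E\int_0^T\ip a{Q\eta}\,dt\le\lambda EM+C\cN .
\ee

\step2 Mark attempts independently with probability $\theta=1/\log D$. Let $b=\lceil\ep\theta D\rceil$ and $L=\lceil\ep^{-2}\rceil$. Divide time at each site $y$ into {\it cells}. A cell ends with its first marked attempt from a neighbor of $y$, or its $b$th marked attempt from distance two, whichever comes first. Put
\[
K_0(x)=\prod_{i=1}^d\frac{1-\alpha}{1+\alpha}\,\alpha^{|x_i|},\qquad\alpha=D^{-1/2}.
\]
A sojourn at $y$ which begins with a successful jump is {\it young} until $L$ further cells of $y$ have ended, or until $\int K_0a(y)\,dt$ has increased by $L/D$. After that it is {\it old}. All other sojourns are old from the start.

Apart from one per sojourn, the cells which end during sojourns have mean number at most
\[
\theta E\int\bigl(\ip an+D\ip a{Q\eta}/b\bigr)dt\le C\cM/\ep .
\]
Together with \eqref{coul} for $K_0$, this shows that on average at most $(C\ep+o(1))\cM+C\cN$ sojourns are ever old.

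\step3 Let $k'(j,z)$ count the young particles among those counted by $k(j,z)$. Consider $\sum f(n_t(y))$, summed over young particles. Regard each attempt as a removal followed by an insertion. Since
\[
f(n)+n\bigl(f(n)-f(n-1)\bigr)=1\qquad(n\ge1),
\]
removals decrease the sum at exactly the rate at which young particles make attempts. A successful insertion at $z$ adds at most $f(k)+k'/2$. A blocked attempt adds at most half the number of young neighbors of $w_j$. Blocked attempts have equal rates in the two directions, so in the drift this number may be replaced by $k'+1$. Each attempt ends a sojourn, and $f(k)\le f(k')+(k-k')/2$. Thus
\be\label{lyap}
EM\le\frac1DE\sum_{(j,z)}\Bigl(f(k')+\frac k2\Bigr)+(C\ep+o(1))\cM+C\cN .
\ee

\step4 Let $\Omega$ be the set of probes of marked attempts. An element $\alpha$ of $\cA$ is a site $y$ together with a run of at most $L$ consecutive complete cells of $y$. The set $\Omega_\alpha$ consists of the marked probes $(j,z)$ in this run with $z\sim y$ and $w_j\ne y$, keeping for each $z$ only the last $D^{3/4}$. Then $|\Omega_\alpha|\le\Delta:=2Lb$. Two sites have at most two common neighbors, so twins must be overlapping runs at the same site. Hence each $\alpha$ has at most $2L^2$ twins.

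For each sojourn put into $X$ the run of complete cells in its youth, if there are any. Omit the sojourn, however, if the attempt which began it was preceded in its cell by $\log^2D$ attempts from neighbors of $y$. Then $n_\omega\le k'(\omega)$, and $X$ contains no two distinct twins. We claim that
\be\label{loss}
\frac1DE\sum_{(j,z)}f(k')=\frac1{\theta D}E\sum_\Omega f(k')\le\frac1{\theta D}E\sum_\Omega f(n_\omega)+(C\ep+o(1))\cM .
\ee
Incomplete cells reduce $\sum n_\omega$ by at most $4b$ per sojourn. An omission requires $\log^2D$ specified attempts to be unmarked, which has probability at most $1/D$. It remains to control the cutoff at $D^{3/4}$.

Let $s=\sqrt D$ and $\phi=\int_0^{s-1}Ph_r\,dr$. The one-dimensional factors of $h_s$ are at most $e^{-2\alpha+\alpha^2}\alpha^{|x_i|}$, with $\alpha=D^{-1/2}$. So $Ph_{s-1}\le eh_s\le CK_0$, and for $z\sim y$,
\[
\mathcal L\,\phi\eta(z)=Ph_{s-1}a(z)-Pa(z)\le C\sqrt D\,K_0a(y)-Pa(z).
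\]
By \eqref{coul} for the kernels $P^2h_r$, on average only $o(D\cM)$ probes have $\phi\eta(z)>D^{-1/3}$. Since $f\le1$ we may ignore them. Now take any other probe at $z$ and a young particle at $y\sim z$. The attempt itself changes $\phi\eta(z)$ by at most $D^{-1/2}$. So the expected number of later probes at $z$ during this youth is at most $2D^{2/3}+CL\sqrt D$. The cutoff therefore removes the pair with probability $O(D^{-1/12})$, and \eqref{loss} follows from \eqref{meank}.

\step5 Let $\psi(n)=f(n)-p(\lambda)-p'(\lambda)(n-\lambda)$. Since $p$ is concave, $\bar\psi\le0$ and $\psi(n)\le n/2$. We claim that, with probability tending to one as $N\to\infty$,
\be\label{good}
M\le\cN\qquad\text{or}\qquad\sum_\Omega\psi(n_\omega)\le\ep\theta DM .
\ee
Suppose that \eqref{good} fails and $M=m$. We may assume that at most $2\theta m$ attempts are marked. Their record, with $r_0=4$, takes at most $e^{Cm}$ values and determines the family $(\Omega_\alpha)$. There are at most $CmD$ indices $\alpha$, and by adding empty sets we may take $|\cA|=\lceil CmD\rceil$. The failure of \eqref{good} implies that $cm\le|X|\le m$, and that $X$ is not $\ep'$-Poisson for $\cT=\{1\}$ and some fixed $\ep'$.

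For a prescribed $X$ to occur, each of its elements requires an attempt directed at a prescribed site $y$. This must be one of the first $2\log^2D$ attempts from neighbors of $y$ in a cell of prescribed number. These attempts are distinct, and once its position in the cell is given, each can be recognized before its direction is drawn. So $X$ has probability at most $(2\log^2D/D)^{|X|}$. By Lemma~\ref{count}, for large $D$ the probability of failure with $M=m$ is at most
\[
e^{Cm}\sum_{cm\le k\le m}(C\log^2D)^ke^{-ck(\log D)^{1/3}}\le e^{-m}.
\]
This proves the claim. Since $M$ is dominated by a Poisson variable of mean $NT$, the exceptional event does not affect the estimates.

Combining \eqref{meank}--\eqref{good} gives
\[
EM\le\bigl(p(\lambda)+\lambda/2+C\ep+o(1)\bigr)EM+C\cN .
\]
As $p(\lambda)+\lambda/2<1$, this proves Theorem~\ref{main}(a).

\section{Proof of Theorem~\ref{main}(b)}\label{active}

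Suppose that (b) fails. Then along a sequence $d\to\infty$ there are densities $\rho=\lambda/D$, with $\lambda=\lambda_d\ge\ls+\ep_0$, and times $T$ at which the mean number of active particles is at most $2ND^{-3}$. Clearly $T\ge1$. Write $\sigma=\eta_T$, also regarded as a set, and call a sojourn {\it final} if it lasts until $T$. Fix $\ell=200$ and define the remaining activity and its averages by
\[
u_t=\int_t^Ta_s\,ds,\qquad B(y,t)=Qu_t(y),\qquad B_l(y,t)=(D-1)P^lu_t(y).
\]
Thus $B(y,t)$ measures the contacts still to come at $y$. We will show that the branching of Remark~\ref{heur} prevents these quantities from all reaching zero. The steps are as follows:

\begin{enumerate}[{\bf Step 1:}]
\item Allow martingales to use a little information about the future.
\item Show that such information predicts a smoothed version of $u_t$.
\item Deduce predictions of $B_\ell$ and $B$.
\item Bound the second moment of the final density.
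\item Show that most final sojourns begin in a controlled way.
\item Show that final particles are found everywhere.
\item Show that few of them arrive when $B$ is nearly zero.
\item Estimate one generation of the branching process.
\item Iterate this estimate, using Lemma~\ref{count}.
\item Deduce an upper bound on a quadratic form.
\item Show that this bound fails when $\lambda>\ls$.
\end{enumerate}

In this section, bounds on numbers of sites, probes, or sojourns refer to expectations unless a probability is mentioned. We write $\ep_L$ for any quantity with $\lim_{L\to\infty}\limsup_d\ep_L=0$.

\step1 An {\it advice} is a discrete random variable $S$, which may depend on the whole trajectory and on auxiliary coin tosses. Its {\it cost} $H$ is its entropy. A random set of mean size at most $x$, where $x\ge ND^{-1000}$, costs $O(x\log D)$. Given an advice, we call a process or a time {\it predictable} if on each event $\{S=s\}$ it agrees with a predictable process or a stopping time which depends on $s$.

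If $Z^s\ge0$ and $EZ^s\le1$ for each $s$, then $\sum_s\Pr(S=s)Z^s$ has mean at most one, and Jensen's inequality gives
\be\label{adv}
E\log Z^S\le H .
\ee
For example, a set $Z$ determined by $S$ initially contains between $\rho E|Z|/2-CH$ and $2\rho E|Z|+CH$ particles. We use three further consequences.

\smallskip\noindent
(A) Let $F$ be a predictable function of an attempt. Write $\sum F$ for its sum over attempts and $\int F$ for the compensator. If $|F|\le1$, the exponential supermartingale gives
\be\label{A}
E\Bigl(\sum F-\int F-\int F^2\Bigr)\le H .
\ee
Hence if $|F|\le\Gamma$ and $0<\kappa\le1$, then
\[
E\Bigl|\sum F-\int F\Bigr|\le\kappa E\int|F|+\Gamma(H+1)/\kappa .
\]

\noindent
(B) Let $Z_i$ be $[0,1]$-valued processes, started at predictable times, which are supermartingales for each fixed $s$. Suppose that no attempt changes more than $\Gamma$ of them. Then for $0<\kappa\le1/2$,
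\[
E\sum_iZ_i(T)\le(1+2\kappa)E\sum_iZ_i(\text{start})+2\Gamma H/\kappa .
\]
Indeed, the drift of $Z_i-\kappa Z_i^2$ is at most $-\kappa$ times the rate of squared jumps of $Z_i$. So the exponential of $\kappa/\Gamma$ times the total increment of these processes is a supermartingale, and \eqref{adv} applies.

\smallskip\noindent
(C) Watch each site $y$ of a set $Z$ from a predictable time until $\int Qa(y)\,dt$ has increased by $b$. The probes at watched vacant sites with $k\le L$ number at most $C(L+1+b)E|Z|+CD(H+1)$. To see this, note that $n(y)+\eta(y)$ increases only at contacts. So the number of its decreases from values at most $L+1$ is bounded by $L+1$ plus the number of contacts. A probe at $y$ fails to decrease it only if the attempt is directed at $y$ or is blocked. Thus the rate of these probes is at most twice the rate of such decreases plus $2Qa(y)$. Now apply (A).

\step2 Let $\zeta=d^2+d\xi$, with $\xi$ standard exponential, and let $K=Eh_\zeta$. We have $h_s(x)=\prod_iq_{s/d}(x_i)$, where $q_t(j)=e^{-t}I_j(t)$. For $j\ge0$ the Bessel functions satisfy $I_j'=I_{j+1}+(j/t)I_j$ and, by \cite{Am},
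\[
\frac{I_{j+1}(t)}{I_j(t)}\ge\frac t{j+1+\sqrt{t^2+(j+1)^2}}\ge1-\frac{j+1}t .
\]
So $tq_t(j)$ is nondecreasing in $t$. Also $q_t(j+i)\le C_iq_{t+1}(j)$, by the semigroup property. Hence for $s\ge d^2$ and $|x-y|\le r$ the ratio
\be\label{ratio}
h_s(w-y)/h_{s+d}(w-x)
\ee
is a product of $d$ factors, at most $r$ of them bounded by $C_r$ and the others by $1+1/d$. Since $Eh_{\zeta+d}\le eK$, it follows that $K(x)\le C_0K(x')$ for $x\sim x'$.

We construct an advice of cost at most $ND^{-500}$, and predictable times $t_0(y)$, such that
\be\label{smooth}
\begin{gathered}
P^\ell Ku_{t_0}(y)\text{ is determined by the advice to within }D^{-4},\\
P^\ell Ku_{t_0}(y)\le CD^{21},\qquad P^\ell Ku_{t_0}(y)\ge cD^{21}\text{ unless }t_0=0 .
\end{gathered}
\ee
Fix a maximal 2000-separated set of {\it centers}. For a center $x$ let $t(x)$ be the first time at which $\int_0^tKa(x)\,ds$ reaches $\lfloor Ku_0(x)-D^{21}\rfloor_+$. Let $t_0(y)=t(x)$ for the center $x$ nearest to $y$.

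Order the centers by $t(x)$. For each one, the advice names the nearest earlier center $x'$, at distance $r_x$. It also gives the increase of $\lfloor\int_0^tKa(x)\,ds\rfloor$ between $t(x')$ and $t(x)$, which is at most $3C_0^{r_x}D^{21}$. This makes all the times $t(x)$ predictable. The cost is $O(\log D\sum_xr_x)$, plus $O(\log(2+T))$ for the first center. Centers with $r_x>j$ are more than $j$ apart, so packing balls gives $\sum_xr_x\le CND^{-999}$.

Next, for $y$ within distance $2000+\ell$ of $x$, the value $Ku_{t(x)}(y)$ is the integral of the bounded function \eqref{ratio} against the measure $\Pr(\zeta\in ds)\,h_{s+d}(w-x)u_{t(x)}(w)$. This measure has mass $O(D^{21})$. By Hoeffding's inequality, some $D^{60}$ sample points approximate all these integrals to within $D^{-5}$. Add to the advice the mass and the one-dimensional factors of \eqref{ratio} at these points, to precision $D^{-30}$. This costs at most $D^{62}$ per center and gives \eqref{smooth}.

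\step3 We first bound the noise in \eqref{grad}. Let $\phi$ be a symmetric kernel with $|\phi|\one_Y\le\gamma$ for every $r$-separated set $Y$, where $D^{-100}\le\gamma\le C/D$. Put $W(y,t)=(I+P)|\phi|u_t(y)$, and let $t'(y)$ be predictable times. Then for all but $(D+1)^r(H+ND^{-500})$ sites $y$,
\be\label{noise}
\bigl|\phi(\eta_t-\sigma)(y)-(I-P)\phi u_t(y)\bigr|\le\gamma^{1/3}\bigl(1+W(y,t)\bigr)
\ee
for all $t\ge t'(y)$ with $W(y,t')-W(y,t)\le D^{30}$.

The left side is the size of the increment over $[t,T]$ of the martingale part of $\phi\eta(y)$. Let $\kappa=\gamma^{1/3}/4$, and consider the grid of times at which $W$ has fallen by a multiple of $\gamma$ since $t'$. If \eqref{noise} fails, then the increment from some grid time reaches $\pm\kappa(1+W')$, where $W'$ is the decrease of $W$ since that grid time. Take a maximal $r$-separated set $Y$ of failing sites, and add it to the advice together with the signs and grid indices. Apply \eqref{A} to $\kappa/2\gamma$ times the signed sum of these stopped martingales. Since $|F|\le\kappa$ and $\int|F|\le(\kappa/2\gamma)\sum W'$, we get
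\[
\frac{\gamma^{-1/3}}{32}E|Y|\le H+C\bigl(E|Y|+ND^{-500}\bigr)\log D,
\]
which proves the assertion.

We use \eqref{noise} first at long range. Define
\[
\Theta_1=\int_0^\infty\Pr(\zeta>s)h_s\,ds,\qquad
\Theta_2=\int_0^\infty\bigl[E\zeta\,\Pr(\zeta>s)-E(\zeta-s)_+\bigr]h_s\,ds .
\]
Then $(I-P)\Theta_1=I-K$, $(I-P)\Theta_2=\Theta_1-(E\zeta)K$, and $0\le\Theta_2\le D^2\Theta_1$. Since $P^\ell\le CD^{-100}$, the kernels $P^\ell\Theta_i$ admit $r=2\ell+1$ and $\gamma=D^{-90}$. At time $t_0$, \eqref{noise} for $P^\ell\Theta_2$ gives $P^\ell\Theta_1u_{t_0}(y)\le D^{24}$. Then \eqref{noise} for $P^\ell\Theta_1$ gives
\[
P^\ell u_{t_0}(y)=P^\ell Ku_{t_0}(y)+P^\ell\Theta_1(\eta_{t_0}-\sigma)(y)+O(D^{-6}).
\]
Add to the advice a sample of $\sigma$ at rate $D^{-60}$. By Chebyshev's inequality it determines $P^\ell\Theta_1\sigma(y)$ to within $D^{-4}$, except with probability $D^{-20}$. When $t_0=0$ we may likewise replace $\eta_0$ by its mean. Add also the list of exceptional sites.

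At the other sites, subtracting the activity observed since $t_0$ gives a predictable process $\Bh_\ell$, which for $t\ge t_0$ differs from $B_\ell$ by a constant of size at most $D^{-2}$. Set $\Bh_\ell=\infty$ before $t_0$ and at exceptional sites. Note that $\Bh_\ell(y,0)$ is a function of the advice.

Now let $t_1(y)$ be the first time at which $\Bh_\ell\le D^2$. For $3\le j\le\ell$ put
\[
\Phi_j=(D-1)\sum_{l=2}^{j-1}P^l-I-P,\qquad\text{so that}\qquad(I-P)\Phi_ju_t=B-B_j .
\]
We have $|\Phi_j|\le Q+CD\sum_{l=3}^{\ell-1}P^l$. So these kernels admit $r=5$ and $\gamma=C/D$, and have $W\le C(B+B_3+\dots+B_\ell)$. Also $\Phi:=\Phi_\ell\ge Q/2$. Define
\[
v=\Phi\sigma,\qquad\Bs(y,t)=\Bh_\ell(y,t)+\Phi\eta_t(y)\quad(t\ge t_1),
\]
with $\Bs=\infty$ earlier. At $t=t_1$, \eqref{noise} shows that $W\le CD^2$, and that $B\ge D^2/2$ unless $t_1=0$. So \eqref{noise} applies at all $t\ge t_1$. Using it also for $(D-1)P^\ell$, we get
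\be\label{pred}
\begin{gathered}
|\Bs-B-v|\le D^{-1/4}(1+B+v),\qquad B_3+B_4\le C(1+B+v),\\
B_{\ell+1}\le(1+o(1))(B_\ell+DP^\ell\sigma)+1 .
\end{gathered}
\ee
Add the new exceptional sites to the list. The resulting advice $S_1$ costs at most $ND^{-13}$, and at most $ND^{-13}$ sites are listed.

We need one more, deterministic, fact. Let $\nu(w)=\int a_t(w)\one\{B_\ell(w,t)\le b\}\,dt$, with total mass $|\nu|$. Ordering pairs by time gives
\be\label{window}
(D-1)\frac{|\nu|^2}N\le(D-1)\ip\nu{P^\ell\nu}\le2b|\nu|,\qquad\text{so}\qquad|\nu|\le3b\cN .
\ee

\step4 Define the {\it energy} of a set $Z$ to be $D\|P\one_Z\|^2=|Z|+\ip{\one_Z}{Q\one_Z}$, and let $\cE$ be the mean energy of $\sigma$. Then
\be\label{mom}
|\sigma|^2\le\cN\cE,\qquad E\sum_{y\in\sigma}(1+v(y))\le C\cE,\qquad E\sum_y(1+v(y))^2\le CD\cE .
\ee
We prove that
\be\label{energy}
\cE\le C\cN,\qquad\text{and hence}\qquad\lambda\le C,\quad E\sum_zn_T(z)^2\le CN .
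\ee
By the triangle inequality it suffices to bound the energies of the parts of a partition of $\sigma$ into boundedly many sets. Active particles and those at listed sites have energy $o(\cN)$. For any other $y\in\sigma$, let $T_y$ be the start of its last period of isolation. Assign $y$ to the dyadic class $b$ with $b\le1+v(y)<2b$.

Fix $b$, and let $\tau(y)$ be the first time at which $\Bs\le10b$. In class $b$, \eqref{pred} gives $B(y,\tau)\ge b$ unless $\tau=0$. Say that a particle is {\it released} when its last neighbor leaves; this happens at rate at most $a(y)$. By \eqref{window} and (A), at most $C(b\cN+|\sigma|)$ periods of isolation meet the intervals $[\tau(y),T]$.

During such a period, starting no earlier than $\tau(y)$, let $x_t$ be the increase of $\int Qa(y)\,dt$ plus the sum of $Q(y,y')$ over releases at sites $y'$. This sum has jumps at most $6/D$ and grows at mean rate at most $Qa(y)$. The period ends at rate $Qa(y)$. So $e^{x_t/3}$, set to zero when the period ends, is a supermartingale. Stop it when $x_t\ge\sqrt b$ and apply (B) with $\Gamma=D^4$. At most $C(b\cN+|\sigma|)e^{-\sqrt b/3}+ND^{-8}$ particles of class $b$ have $x_T\ge\sqrt b$. Over all classes, these have energy at most $C|\sigma|$.

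The remaining particles have $T_y\ge\tau(y)$ and $x_T<\sqrt b$. In particular $B(y,T_y)<\sqrt b$. They are of three kinds.

Those with $T_y=0$ were isolated initially. Their energy is at most $|\sigma|+CND\rho^2e^{-\lambda}\le C|\sigma|$.

Those released at time $T_y$ have energy at most $\sum(3+2\sqrt b)$, as we see by ordering pairs according to $T_y$. By \eqref{mom} the mean of this is at most $C(|\sigma|\cE)^{1/2}$.

The others arrived at time $T_y$ with no neighbors. For class $b$, add to the advice a sample of $\sigma$ at rate $1/(b\sqrt D)$. The total cost is $H_b\le C|\sigma|\log D/(b\sqrt D)$. Since $\Phi\le C/D$, Bernstein's inequality gives an estimate $\vh$ with
\be\label{vhat}
|\vh(y)-v(y)|\le D^{-1/8}(b+v(y)),
\ee
except with probability $e^{-cD^{1/4}}$. Let $b'=\sqrt b+20bD^{-1/8}$. Watch each site with $b/2\le1+\vh\le3b$, from the first time that $\Bs\le\vh+b'$ until $\int Qa\,dt$ has increased by $2b'$. By \eqref{pred} and \eqref{vhat}, the arrivals in question take place at watched sites. By (C) with $L=0$, and (A), they number at most $CH_b$ plus $Cb'/D$ times the number of watched sites. Multiply by $Cb$ and sum over $b$. The energy of this part is at most
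\[
\frac CDE\sum_y\Bigl((1+v)^{3/2}+D^{-1/8}(1+v)^2\Bigr)+o(|\sigma|)\le C\cN^{1/4}\cE^{3/4}+o(\cE).
\]
Altogether $\cE\le C\cN^{1/4}\cE^{3/4}+o(\cE)$, which proves \eqref{energy}.

\step5 Define
\[
g(n,\beta)=\int_0^1x^ne^{-\beta(1-x)}dx,\qquad g(n,0)=1-f(n),\quad g(0,\beta)=1-p(\beta).
\]
This function is convex in $n$. It satisfies $\partial_\beta g=g(n+1,\beta)-g(n,\beta)$ and, by an integration by parts, $n(g(n-1,\beta)-g(n,\beta))\le g(n,\beta)$.

Follow a sojourn at $y$ from some time on. Let $I_t$ indicate that it continues, and let $\beta_t$ start at $\beta$ and decrease at rate $Qa(y)$ until it reaches 0. The sojourn ends at rate $\one\{n\ge1\}$. If $r$ is the rate of blocked contacts, $n$ decreases at rate $(1-1/D)n-r$ and increases at rate $Qa(y)-r$. It follows that
\be\label{surv}
\begin{gathered}
I_t\,g(n_t(y),\beta_t)\text{ is a supermartingale},\\
I_t\,4^{-n_t(y)}e^{-3\beta_t}\text{ is a submartingale until }\beta_t=0 .
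\end{gathered}
\ee

We claim that all but $\ep_L\cN$ final sojourns begin, at time 0 or with a successful jump, with $n$, $B$, and $v$ at most $L^2$. Let $F=(1-\Bh_\ell/L)_+$. By \eqref{grad} and (A),
\be\label{stock}
E\Bigl(\ip{F_0}{\eta_0}+\int\ip{dF}\eta\Bigr)\le2|\sigma|+E\int\ip{(I-P)F}a\,dt+o(\cN).
\ee
Here we used $\int\ip{(I+P)F}a\,dt\le CD^2N$, which follows from \eqref{window} and the bound $B_3(y,t_1)\le CD^2$. Neighbors of listed sites contribute $o(\cN)$, since $u_{t_1}(w)\le CDB_4(w,t_1)\le CD^3$ at unlisted $w$. At all other sites, Jensen's inequality and \eqref{pred} give
\[
(I-P)F\le\one\{B_\ell\le L+1\}\bigl(o(1)+2(1+DP^\ell\sigma)/L\bigr).
\]
By \eqref{window}, \eqref{energy}, and Cauchy--Schwarz, the right side of \eqref{stock} is then at most $C\cN$, with $C$ independent of $L$. So for some $b\in[L/2,L]$, at most $C\cN$ sites are occupied at the first time that their $\Bh_\ell\le b$.

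At most $C\cN/L$ final particles have $v>L/8$. If $v\le L/8$ and the time just mentioned is positive, then $B\ge L/4$ at that time. By \eqref{surv} and (B), at most $C\cN g(0,L/4)\le C\cN/L$ of the sojourns then in progress are final. At most $CL\cN$ sojourns begin at or after that time, by \eqref{window}. Among these, \eqref{surv} shows that at most $C\cN/L$ final ones begin with $n>L^2$ or $B>L^2$. Only $o(\cN)$ begin with a blocked attempt and $n\le L^2$. This proves the claim.

Let $S_2$ consist of $S_1$, the sample of Step~4 with $b=1$, and a list of the sites where \eqref{vhat} fails. At an unlisted site with $\vh\le D^{1/20}$, wait until $\Bs-\vh\le D^{1/20}$. Let $\Bh$ start at that value and then decrease at rate $Qa(y)$. Set $\Bh=\infty$ earlier, and $\Bh=\vh=\infty$ at all other sites. By \eqref{pred}, $\Bh=B+o(1)$ uniformly wherever $\Bh$ is finite, and $\Bh$ is finite wherever $\vh<\infty$ and $B\le\log D$.

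Call a probe $(j,z)$ {\it $L$-tame} if $\vh(z)$, $\Bh(z,t_j)$, and $k(j,z)$ are at most $L$, if $z$ is vacant, and if it is among the first $L^3$ such probes at $z$. The vacancy condition excludes $o(N)$ probes, by \eqref{window}, since these occur at rate at most $(L+1)a(z)$. The last condition excludes $\ep_LN$ probes. Indeed, by (C) at most $CN/L^2$ sites reach the limit $L^3$, and we may apply (C) again at those sites.

Call a sojourn {\it $L$-tame} if it is begun by an attempt directed along an $L$-tame probe, or if it begins at time 0 with $\vh,\Bh,n\le L$. From now on every advice contains $S_2$ and costs at most $\cN D^{-1/4}$. Tame sojourns have the following properties.

\begin{enumerate}[(T1)]
\item All but $\ep_L\cN$ final sojourns are $L$-tame.
\item A set $Z$ determined by the advice carries at most $C_LE|Z|/D+o(\cN)$ tame sojourns.
\item Label a tame sojourn by its site and the index of its probe, with index 0 at time 0. For each fixed value of $S_2$, any $i$ prescribed labels all occur, as distinct sojourns, with probability at most $(C/D)^i$.
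\item Follow tame sojourns from predictable times. The number which end before $T$ is at least $E\sum(1-g(n,\Bh_+))-o(\cN)$, with $n$ and $\Bh$ evaluated at those times. Up to $o(\cN)$, a fraction at least $c_L$ are final.
\end{enumerate}

Properties (T1) and (T2) follow from the above and (A), and (T3) holds as in Section~\ref{frozen}. In union bounds based on (T3) we need only consider $e^{\cN}$ values of the advice, since values of probability below $e^{-\cN}$ have total probability $o(1)$.

For (T4), take a maximal disjoint family of groups of $\lceil\log^2D\rceil$ sites which carry tame sojourns and have a common neighbor. For a fixed value of $S_2$, (T3) shows that $i$ such groups exist with probability at most $(ND^{-10})^i/i!$. By \eqref{adv} there are therefore $O(\cN D^{-1/2}\log D)$ groups. Add their sites to the advice, and stop counting the $o(\cN)$ sojourns there as tame. No site now has more than $\log^2D$ neighbors carrying tame sojourns. So (B) applies to \eqref{surv} with $\Gamma=C\log^2D$, and gives (T4).

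\step6 {\it If a set $Z$ is determined by the advice and $E|Z|\ge cN$, then for large $L$ it carries at least $c'\cN$ final $L$-tame sojourns.}

By (T4) it suffices to find this many tame sojourns. Let $Z_0=\{y:\Bh_\ell(y,0)\le L/2\}$. If $E|Z\cap Z_0|\ge cN/2$, then $Z\cap Z_0$ contains at least $c\cN/5$ initial particles. All but $\ep_L\cN$ of them have $\vh$, $\Phi\eta_0$, and $n_0$ at most $L/4$, and these are tame.

Otherwise $E|Z\setminus Z_0|\ge cN/2$. All but $\ep_LN$ of these sites have $\vh\le L/9$ and $n_T\le\sqrt L$. By \eqref{pred} they have $B\ge L/4$ when $\Bh$ first satisfies $\Bh\le L$. From that time on, $2^{-n_t(y)}\exp(\frac12\int Qa(y)\,dt)$, set to zero at the first probe at $y$, is a supermartingale. By (B), at most $C2^{\sqrt L}e^{-L/8}N+o(N)$ of these sites have no further probe. The last probe at a site has $k\le n_T$. So $Z$ carries at least $cN/4$ tame probes, and (A) completes the proof.

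\step7 {\it The number of final sojourns which begin with $B\le1/L$ is $\ep_L\cN$.}

Suppose not. Then along a subsequence there are $b=b_d\to0$ and a fixed $L$ such that $c\cN$ final $L$-tame sojourns begin with $\Bh\le b$. Only $o(\cN)$ of them begin at time 0. Indeed, given $\eta_0(y)=1$, count the initial particles at distance two from $y$ which have an occupied neighbor, with neither clock ringing in $[0,1]$. This count has mean at least $cD$ and variance $O(D)$, so $B(y,0)\ge c$ with probability $1-o(1)$.

Let $Z_t=\{y:\Bh(y,t)\le b\}$ and $G(\cdot,t)=Q\one_{Z_t}/D$. Then $G$ is nondecreasing in $t$, and
\be\label{quiet}
\int\ip Ga\,dt=o(\cN).
\ee
Ordering pairs as in \eqref{window} shows that at most $3c_1N$ sites have $G<c_1$ when they enter $Z_t$. Call a probe {\it cold} if $G(z,t_j)\ge c_1$, and {\it cool} if $G(z,t_j)\ge c_1/4$. For small $c_1$, (A) shows that there are at least $cN$ cold tame probes. Say that $y$ {\it covers} $(j,z)$ if $y\sim z$ and $y\ne w_j$. We obtain a contradiction in three stages.

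(i) {\it Only $o(N)$ cool probes are covered by $\sigma$.} By \eqref{quiet}, all but $o(\cN)$ of the attempts directed along cool probes succeed and begin final sojourns. Hence there are $O(N)$ cool probes, and by (T1) all but $\ep_{L'}N$ of them are $L'$-tame. By (T4) and (A), the sum of $1-g(k,\Bh_+)$ over the tame ones is $o(N)$. So all but $o(N)$ of these have $k=0$ and $\Bh=o(1)$. Only $o(N)$ sites have a contact after that level of $\Bh$, and only $O(\cN)$ sites receive a particle along a cool probe. At the other sites these probes are not covered. Now let $L'\to\infty$.

(ii) {\it Cold probes come in large groups.} Suppose that an attempt from $w$ has a set $J$ of cold directions with $|J|\le\ep D$. For each direction $e'$,
\[
\min\bigl(G(w+e'),\ep\bigr)\ge D^{-2}\,\#\{(e,e''):e\in J,\ e''\ne-e,\ w+e'+e+e''\in Z_t\}.
\]
Summing over $e'$ gives $P\min(G,\ep)(w)\ge c_1|J|/2D$. On the other hand, the sum of $\min(G,\ep)$ over the targets of all attempts is at most $\ep|\sigma|+o(\cN)$, by \eqref{quiet}. By (A), such attempts therefore carry at most $C\ep N/c_1+o(N)$ cold probes. Fix $\ep$ small, and call an attempt {\it broad} if it has more than $\ep D$ cold probes. There are $O(\cN)$ broad attempts, and their cold probes lie at $cN$ or more distinct sites.

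(iii) Sample broad attempts at rate $\beta=D^{-1/2}$, and sites at rate $D^{-3/2}$. The sampled sites give an estimate $\widehat G(z,t)$ which is within $c_1/4$ of $G(z,t)$ for all $t$, except with probability $D^2e^{-c\sqrt D}$. Let $\Pi$ be the set of probes of sampled attempts with $\widehat G\ge c_1/2$. By (i), $\sigma$ covers only $o(\beta N)$ probes of $\Pi$.

The set $\Pi$ is determined by the record of the sampled attempts and of the entrances of sampled sites into $Z_t$. So we may add it to the advice. Choose one cold probe of a broad attempt at each site which has one. At least $cN$ sites $y$ cover $cD$ of the chosen probes, and $y$ covers at most two probes of any attempt. By Chebyshev's inequality, the set $Z$ of sites which cover at least $c_2\beta D$ probes of $\Pi$ has $E|Z|\ge cN$. By Step~6, with probability bounded below there is a set $F\subset Z\cap\sigma$ of $i=\lfloor c\cN\rfloor$ sites with tame final sojourns.

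Suppose that $F$ covers at most $\ep'\beta N$ probes of $\Pi$, and list $F$ in any order. At each stage, at most $C\ep'N$ sites of $Z$ have half of their probes already covered. Any other site of $Z$ covers $c_2\beta D/2$ new probes, which can happen at most $C\ep'\cN\le i/2$ times. So there are at most $(2N)^i(C\ep')^{i/2}/i!$ such sets $F$. By (T3), for small $\ep'$ one of them occurs with probability at most $e^{-2\cN}$ for each value of the advice. Thus, with probability bounded below, $\sigma$ covers $\ep'\beta N$ probes of $\Pi$. This is the contradiction.

\step8 We now choose parameters in the order
\[
\ep,\ R,\ l_0,\ R_1,\ \delta_1,\ \delta,\ \delta',\ L_{l_0},\dots,L_0,\ R_2 .
\]
Greek letters denote small numbers and the others large ones, each in terms of its predecessors. Let $J_l$ be the set of attempts which end $L_l$-tame sojourns, with $J_{l_0+1}=\emptyset$, and let $J=\bigcup_lJ_l$. Let $X$ be the set of isolated $y\in\sigma$ such that
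\begin{itemize}
\item the final sojourn at $y$ is $L_l$-tame for every $l$ and begins with $\Bh\ge\delta_1$;
\item $y$ covers at most $R_2D$ probes of attempts in $J$.
\end{itemize}
We have $Q\sigma(w_j)\le2v(w_j)\le C$ for $j\in J$. So Markov's inequality, (T1), and Step~7 give $E|\sigma\setminus X|\le\ep^2\cN$. Let $n(j,z)$ be the number of sites of $X$ which cover $(j,z)$, and let $t_b(y)$ be the first time at which $B(y,t)\le b$.

Let $G(y,t)\in[0,R_1/\delta']$ be predictable and nondecreasing in $t$. Put
\[
U_l[G]=E\sum_{j\in J_l}G(w_j,t_j),\qquad\cC[G]=E\sum_{y\in X}\int_0^\delta G(y,t_b(y))\,db .
\]
We claim that
\be\label{gen}
\Bigl(1+\frac\delta{p(\delta_1)}\Bigr)U_l[G]\ge\frac1DE\sum_{\substack{j\in J_{l+1}\\z\sim w_j}}G(z,t_j)f(n(j,z))+\frac{1-\delta}2\,\cC[G]-\delta\cN .
\ee
The two main terms correspond to the two kinds of offspring in Remark~\ref{heur}.

For $x>0$, follow each $L_l$-tame sojourn from its first moment with $G>x$, apply (T4), and integrate over $x$. Note that $\cC[G]$ is the mean of the integral over $x$ of $\sum_{y\in X}\min(\delta,B)$, with $B$ evaluated when $G(y,\cdot)$ first exceeds $x$. A final sojourn at $y\in X$ which is followed from a time after its beginning contributes at least $p(\Bh_+)\ge\frac{1-\delta}2\min(\delta,B)-o(1)$ in (T4). One followed from its beginning contributes at least $p(\delta_1)$. So the part of $\cC[G]$ due to the latter is at most $\delta U_l[G]/p(\delta_1)+o(\cN)$. Applying (A) to all sojourns followed from their beginning, we get \eqref{gen} with error $o(\cN)$ and with the first term on the right replaced by
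\[
\frac1DE\sum_{L_l\text{-tame }(j,z)}G(z,t_j)\bigl(1-g(k(j,z),\Bh_+)\bigr).
\]

Restrict this sum to $j\in J_{l+1}$. By \eqref{pred}, the averages of $B(z,t_j)$ and $k(j,z)$ over $z\sim w_j$ are at most $CL_{l+1}$. Sites with $\vh>L_l$ number $\ep_{L_l}N$, and (T2) applies to the set of sites with many such neighbors. So all but $\ep_{L_l}N$ of the probes of $J_{l+1}$ are $L_l$-tame.

For a tame probe let $i_t$ be the number of contacts of $z$ since $t_j$. Start $\beta_t$ at $\Bh+o(1)>B(z,t_j)$. Then $g(k+i_t,\beta_t)$ is a martingale until $\beta_t=0$. Moreover $n(j,z)\le k+i_T$, unless the next successful jump of the particle at $w_j$ is to $z$; this exception concerns at most one probe per attempt. So (B), with $\Gamma=CD$, lets us replace $1-g(k,\Bh_+)$ by $f(n(j,z))$ at a loss of $o(\cN)$. This proves \eqref{gen}.

\step9 Let $\chi(x)=\int_{\delta'}^\delta\one\{x\le b\}\,b^{-2}db$, so that $\int_0^\infty\chi=\Lambda:=\log(\delta/\delta')$. Let $\tilde\chi$ be $\chi$ rounded down to a multiple of $D^{-1/10}$. Add to the advice a fresh sample $Y$ of $X$ at rate $D^{-1/2}$, and set
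\[
G_0(w,t)=\min\Bigl(\frac{R_1}{\delta'},\ \sqrt D\sum_{y\in Y}Q(w,y)\,\tilde\chi\bigl(\Bh(y,t)\bigr)\Bigr).
\]
Since $B(y,t)$ decreases at rate $Qa(y)$, (A) gives $U_0[G_0]\le(\lambda\Lambda+o(1))\cN$.

By Hoeffding's inequality, at most $2Ne^{-cD^{4/5}}$ eigenvalues of $P$ exceed $D^{-1/10}$ in modulus. Hence there is a fixed family $\cF$ of at most $\exp(ND^{-10})$ functions which approximates every $P\phi$ with $|\phi|\le D^{1/50}$ to within $\sqrt ND^{-1/20}$ in $\ell^2$. We may assume that it is closed under taking positive parts. For nonnegative $m\in\cF$ define
\[
Z=\{m\le R\},\qquad\pi=p(m)\one_Z,\qquad G_{l+1}=P(\pi G_l).
\]

We apply Lemma~\ref{count} with $\cA$ the torus. Let $\Omega$ consist of all sites and all probes of attempts in $J$. Let $\Omega_y$ consist of the neighbors of $y$ and the probes it covers, but replace it by $\emptyset$ if its size exceeds $\Delta=(R_2+1)D$. Each site carries $O(\log^2D)$ of these probes, so there are no distinct twins. Let $\Psi$ consist of $f(n)$, $n$, and
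\[
\psi_1(n)=n\one\{n\le R_1\},\qquad\psi_2(n)=n(n-1)\one\{n\le R_1\}.
\]
The tests are indexed by $m,m'\in\cF$. Those supported on sites are $1$, $\one_Z$, and $\sqrt\pi\,m'$, with $m'$ truncated to $[-1,1]$. Those supported on probes are $(\delta'/R_1)\one_Z(z)G_l(z,\tilde t_j)\one\{j\in J_{l+1}\}$.

Here $\tilde t_j$ is a rounding of $t_j$. Treat simultaneous jumps of the functions $\tilde\chi(\Bh(y,\cdot))$, $y\in Y$, as successive. Let $\tilde t_j$ be the first moment at which $\sum_{l\le l_0}P^{l+1}G_0(w_j,\cdot)$ reaches the largest multiple of a small constant $\ep'$ which it has reached by time $t_j$. The rounding changes $PG_l(w_j,\cdot)$ by at most $\ep'$, for every $m$.

The sets $\Omega_y$ and the tests are thus determined by the record of those jumps, the labels of the sojourns ended by $J$, and a bounded amount of data for each label. Apart from an event of probability $o(1)$, the record takes at most $e^{\cN}$ values. The sum of the weights $(C/D)^{|J|}$ from (T3), over all choices of labels and data, is at most $e^{C\cN}$. Hence the probability that $|X|\ge\cN/2$ and $X$ is not $\ep'$-Poisson is at most
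\[
o(1)+e^{C\cN}\sum_{\cN/2\le k\le|\sigma|}C^ke^{-ck(\log D)^{1/3}}=o(1).
\]

If $|X|\ge\cN/2$ and $X$ is $\ep'$-Poisson, its intensity on sites is $P\phi$ with $0\le\phi\le CD^{1/100}$. Its intensity at a probe differs from that at the corresponding site by $o(1)$. Let $m\ge0$ approximate $P\phi$ in $\cF$; using $m$ in \eqref{poi} changes the sums by $o(N)$. In all other cases put $Z=\emptyset$ and $\pi=0$. Add $m$ to the advice, so that each $G_l$ is predictable.

For small $\ep'$, the first term on the right of \eqref{gen}, with $G=G_l$, is now at least $U_{l+1}[G_{l+1}]-\delta\cN$. Iterating, and recalling that $\delta$ is small in terms of $l_0$ and $\delta_1$, we obtain
\be\label{iter}
\sum_{l=0}^{l_0}\cC[G_l]\le\bigl((2+\ep)\lambda\Lambda+1\bigr)\cN .
\ee

\step10 Let $n_X(z)$ be the number of neighbors of $z$ in $X$. By Chebyshev's inequality for the sample $Y$, and monotonicity in $t$,
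\[
G_0(w,t)\ge\frac1D\sum_{\substack{z\sim w\\n_X(z)\le R_1}}\ \sum_{\substack{y'\in X\setminus\{w\}\\y'\sim z}}\chi(B(y',t))
\]
up to an error whose supremum over $t$ has conditional mean $o(1)$, given $X$ and the trajectory. So $\cC[G_l]$ is bounded below, up to $o(\cN)$, by a sum over nearest-neighbor paths $(y',z_0,\dots,z_l,y)$ with $y',y\in X$. We keep the paths which have $m\le R$ and $n_X\le R_1$ at $z_0$ and $z_l$, and which do not backtrack at either end. This family is invariant under reversal.

Put $\alpha=\pi(z_1)\cdots\pi(z_l)$ and $\alpha'=\pi(z_0)\cdots\pi(z_{l-1})$. A path contributes at least $D^{-l-1}$ times
\[
\iint_{[\delta',\delta]^2}\one\{t_{b'}(y')\le t_b(y)\}\,\frac\alpha{b'^2}\,db\,db' .
\]
Its reversal contributes the same integral with the opposite inequality and with weight $\alpha'/b^2$. Whatever the order of the times, the sum of the two integrals is at least
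\[
\int(\Lambda-|r|)_+\min(\alpha e^r,\alpha'e^{-r})\,dr\ge2\sqrt{\alpha\alpha'}\,\Lambda-2 .
\]
For $l\ge1$ the backtracking paths have total weight at most $2\ip{\one_X}{P^l\one_X}$, whose mean is $o(\cN)$ by \eqref{energy}. Let $A=\sqrt\pi P\sqrt\pi$ and $\tilde n=\psi_1(n_X)\one_Z$. Dividing \eqref{iter} by $\Lambda\cN$, with $\Lambda$ large, gives
\be\label{upper}
\frac1NE\Bigl[\sum_{z\in Z}\psi_2(n_X(z))+\sum_{l=1}^{l_0}\ip{\tilde n}{A^l\tilde n}\Bigr]\le(2+\ep)\lambda+\ep .
\ee

With probability at least $1-3\ep$, the set $X$ is $\ep'$-Poisson, $|X|\ge(\lambda-2\ep)\cN$, and $\sum n_T^2\le CN/\ep$. On this event $|Z^c|\le CN/R$. Cauchy--Schwarz and the test $\one_Z$ then show that $\tilde m=m\one_Z$ has average at least $\lambda-4\ep$.

Since $R_1$ is large, $\bar\psi_1(m)$ and $\bar\psi_2(m)$ are as close as we wish to $m$ and $m^2$ on $Z$. Let $\xi=\sqrt\pi\,(\psi_1(n_X)-\bar\psi_1(m))$. The test with $m'$ approximating $P^2\xi/R_1$ gives $\|P\xi\|^2\le C\ep'N$. (By (T3), $|\Omega|\le CN$ with probability $1-o(1)$.) So $\|A(\tilde n-\tilde m)\|^2/N$ is as small as we wish. Also $\|A\|\le p(R)<1$ and $l_0$ is large. The bracket in \eqref{upper}, which is always nonnegative, is therefore on this event at least
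\be\label{form}
\ip{\tilde m}{(I-A)^{-1}\tilde m}-\ep N .
\ee

\step11 We show that for any function $m\ge0$ with average $\bar m$, and $A=\sqrt{p(m)}P\sqrt{p(m)}$,
\be\label{var}
\frac1N\ip m{(I-A)^{-1}m}\ge2\ls+4\bigl(1+p'(\ls)\bigr)(\bar m-\ls).
\ee
Put $t=m/\ls$ and
\[
p_*=p(\ls)=1-\frac\ls2=0.41199\ldots,\qquad\kappa=\frac12\Bigl(1-\frac{\ls p'(\ls)}{p_*}\Bigr)=0.1608\ldots.
\]
The function $p(m)/m=\int_0^1(1-x)e^{-mx}dx$ is log-convex, so its square root lies above its tangent at $\ls$. Since also $tp(m)$ is increasing, we get $\sqrt{tp(m)}\ge\sqrt{p_*}\,(1+r(t))\ge0$. Here $r(t)=(t-1)(1-\kappa t)$ for $t\le2$, and $r(t)=r(2)$ for $t\ge2$.

Use $\ip m{(I-A)^{-1}m}\ge2\ip m\phi-\ip\phi{(I-A)\phi}$ with $\phi=2\sqrt t$, together with $\ip r{Pr}\ge-\|r\|^2$. The left side of \eqref{var} is then at least four times the average of
\[
F(t)=\ls t^{3/2}-t+p_*\bigl(1+2r(t)-r(t)^2\bigr).
\]
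We have $F(1)=\ls/2$ and $F'(1)=\ls(1+p'(\ls))<1.46$. So it suffices to show that $F$ lies above its tangent at 1. For $t>2$ we have $F'(t)>1.49$, so we need only consider $t=x^2\le2$. There the difference is $p_*(x-1)^2$ times
\begin{multline*}
\frac\ls{p_*}\Bigl(x+\frac12\Bigr)-(x+1)^2\bigl(2\kappa+(1-\kappa x^2)^2\bigr)\\
\ge2.85\,(x+0.5)-(x+1)^2(1.322-0.32x^2+0.026x^4)\\
=0.103+0.206x-1.002x^2+0.64x^3+(0.294-0.052x-0.026x^2)x^4 .
\end{multline*}
For $x\le1$ this is nonnegative, because $0.103+0.216x^4\ge0.29x^2$ and $0.206x+0.64x^3\ge0.72x^2$. For $1\le x\le\sqrt2$ it is nonnegative because $0.206x+0.64x^3+0.168x^4\ge1.014x^2$. This proves \eqref{var}.

Apply \eqref{var} to $\tilde m$, noting that $p(\tilde m)=\pi$. Since $\lambda$ is bounded, \eqref{upper} and \eqref{form} give
\[
2\ls+4(\lambda-\ls)\le2\lambda+C\ep,
\]
with $C$ independent of $\ep$. For small $\ep$ this contradicts $\lambda\ge\ls+\ep_0$. Theorem~\ref{main} is proved.

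\section{Concluding remarks}

Theorem~\ref{main} confines the transition to an interval of densities whose relative width tends to zero. It does not show that $\rho_c^-=\rho_c^+$ in any fixed dimension $d\ge2$, and our argument gives no useful value of $d_0$. The numerical estimate $\rho_c\approx0.3308$ for $d=2$ \cite{GLS4} corresponds to $2d\rho_c\approx1.32$, which is already fairly close to $\ls$.

The assertions of the Fluctuation Conjecture about hyperuniformity at $\rho_c$ remain open for $d\ge2$. They concern arbitrarily large length scales in a fixed dimension, which the local Poisson approximation of Section~\ref{poisson} does not reach.

\end{document}
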